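\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\PH}{\widehat{\mathcal{P}}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Eng}{\mathbf{Eng}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Id}{\operatorname{Id}}

\begin{document}

\title[Nilpotency of Engel Lie algebras]{Nilpotency of Engel Lie algebras in positive characteristic and symmetric tensor categories}
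\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $n$-Engel Lie algebra over a field of characteristic $p>2n^3$ is nilpotent, of class bounded in terms of $n$ alone. No assumption is made on the number of generators. The same holds for operadic Lie algebras in any symmetric tensor category of such characteristic. Zelmanov's theorem gives nilpotency for sufficiently large $p$, and Razmyslov's example shows that it fails for $p=n+2$; our result bounds the exceptional primes by a polynomial in $n$. It follows that finite $n$-Engel $p$-groups have $n$-bounded class for $p>2n^3$, and that Kolchin's theorem for unipotent groups of index $n$ holds in any dimension, finite or not, for $p>16n^3$.

The proof is categorical even for ordinary Lie algebras. We attach to a counterexample a minimal symmetric monoidal category, construct traces in it, and show that the trace of a certain cyclic word is not a norm for $\Z/p$. We then use equivariant Chern--Simons forms to show that for $p>2n^3$ every such word is a norm.
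\end{abstract}

\maketitle

\section{Introduction}

This paper gives a polynomial bound on the characteristics in which the Engel identity fails to imply nilpotency, both for ordinary Lie algebras and for Lie algebras in symmetric tensor categories.

A Lie algebra is called $n$-Engel if $(\ad x)^n=0$ for all $x$. Kostrikin showed that in characteristic $0$ or $p>n$ such algebras are locally nilpotent (\cite{Ko}). Zelmanov proved that in characteristic $0$ they are nilpotent (\cite{Z1}). Hence the same is true in characteristic $p$ outside a finite set of exceptional primes, which depends on $n$. Razmyslov showed that every prime $p\ge 5$ is exceptional for $n=p-2$ (\cite{R1}). For $n\le 5$ no prime $p>n+2$ is exceptional (see \cite{T,V1}).

For general $n$, as far as we know, no subexponential bound on the exceptional primes has been obtained. Zelmanov's proof (see \cite{V2} for an exposition) decomposes multilinear commutators of very high degree under the symmetric group, and transfers to characteristic $p$ when $p$ exceeds this degree. But this degree bounds the nilpotency class, which grows at least exponentially in $n$ (\cite{AR}). In the whole range $p>n$, nilpotency is known under additional hypotheses, such as solvability (\cite{H}) or $\omega$-categoricity (\cite{DT}).

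The theory of Lie algebras in symmetric tensor categories, developed by Etingof in \cite{E}, shows where the difficulty lies. For $p>n$ the Engel identity is equivalent to a multilinear one. So if it implies nilpotency for vector spaces, then it does so in every symmetric tensor category. But the Verlinde category ${\rm Ver}_p$ contains simple Lie algebras with no elements at all, which satisfy an Engel identity just because their symmetric algebras are finite (Example \ref{ver}). Thus a nilpotency theorem has to exclude objects which arguments with elements do not see. (The categorical Engel theorem of \cite{ACE} has a different hypothesis, namely that all simple subobjects act nilpotently.)

Our main result (Theorem \ref{main}) is that {\it for $p>2n^3$ every $n$-Engel Lie algebra of characteristic $p$, in any symmetric tensor category, is nilpotent of class bounded in terms of $n$}. This also gives a new proof of Zelmanov's theorem. We deduce that a locally nilpotent $n$-Engel group with no elements of prime order $\le 2n^3$ is nilpotent of $n$-bounded class, and a version of Kolchin's theorem with no assumption on the dimension. We do not determine the exact threshold (see Question \ref{ques}), and our method gives no estimate for the nilpotency class.

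The proof has two independent parts. The first one works for all $p>n$. Assuming that nilpotency fails, we pass to a minimal symmetric monoidal category generated by a non-nilpotent $n$-Engel Lie algebra $L$. Using theorems of Kostrikin and Higgins, we show that large symmetrizers vanish on tensor powers of $L$. This allows us to define traces of operators on $L$, with values in a twisted commutative algebra without zero divisors. In this algebra the product of $p$ copies of a nonzero element is never a norm for the cyclic permutation of the copies. Applying this to operators of rank one, we find a word $\mu$ for which $\tr(\mu_1\cdots\mu_p)$ is not a norm, where the $\mu_i$ are copies of $\mu$ in disjoint sets of variables.

The second part shows that for $p>2n^3$ this trace is always a norm. Informally, we compare the holonomies of two connections on a $p$-gon. Their characteristic classes differ by the differential of an equivariant Chern--Simons form. By the Engel identity this form is a polynomial of small degree, and in degrees less than $p$ the Poincar\'e lemma is valid (cf. \cite{E}, Subsection 2.4).

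Several of our tools have classical sources. Infinite sums of square zero variables are used by Zelmanov (\cite{Z2}). The counting argument in Section 3 is that of Latyshev (\cite{La}). The passage from an arbitrary relation to the vanishing of a symmetrizer parallels results of Kemer (\cite{Ke}) and of Coulembier, Etingof and Ostrik (\cite{CEO}, Section 4). The construction of traces is a symmetric version of the Razmyslov--Zubrilin method for Capelli identities (\cite{R2,Zu}). Taking $p$-th tensor powers modulo norms is suggested by Ostrik's Frobenius functor (\cite{O}). Finally, the transgression formula is due to Chern and Simons (\cite{CS}), and its equivariant contraction is modeled on \cite{AMM}.

The paper is arranged in the following way. Section 2 introduces the minimal category. In Section 3 we prove the vanishing of symmetrizers, and in Section 4 we construct traces and find one which is not a norm. Section 5, which can be read separately, shows that cyclic words are norms for $p>2n^3$. In Section 6 we deduce the main theorem and its applications.

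\section{Engel Lie algebras in symmetric monoidal categories}

\subsection{The Engel identity}
We fix $n\ge 2$ and a prime $p>n$, and let $\kk=\overline{\mathbb F}_p$. Following \cite{E}, Subsection 4.1, an {\it operadic Lie algebra} in a linear symmetric monoidal category is an object $L$ with an antisymmetric bracket $L\otimes L\to L$ satisfying the Jacobi identity. We write morphisms out of $L^{\otimes r}$ as multilinear expressions in $r$ variables. Put
$$
w_1=x_1,\qquad w_{c+1}=[w_c,x_{c+1}],\qquad s_m=\sum_{\sigma\in S_m}\sigma\in \kk S_m.
$$

\begin{definition}
An operadic Lie algebra is {\it $n$-Engel} if
\begin{equation}\label{engel}
\sum_{\sigma\in S_n}\ad x_{\sigma(1)}\cdots\ad x_{\sigma(n)}(y)=0,
\end{equation}
and {\it nilpotent} if $w_c=0$ for some $c$. We denote by $\Eng$ the quotient of the Lie operad over $\Z$ by relation \eqref{engel}.
\end{definition}

Since $p>n$, for Lie algebras over a field of characteristic $p$ this agrees with the usual definition.

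\begin{example}\label{ver}
Let $p\ge 5$. The simple object $L_3=\mathfrak{sl}(L_2)$ of ${\rm Ver}_p$ has a surjective bracket, so it is not nilpotent. But $S^{p-2}L_3=0$ (see \cite{E}, Subsection 5.1), so it is $(p-2)$-Engel. Hence for $n=p-2$ no $w_c$ vanishes in $\Eng\otimes\kk$. This is a categorical form of Razmyslov's theorem.
\end{example}

We will use two classical results. Neither requires finite generation.

\begin{theorem}\label{classical}
Let $\mathfrak a$ be an $n$-Engel Lie algebra over a field of characteristic $p>n$.

(i) {\rm (Higgins, \cite{H})} If $\mathfrak a$ is solvable then it is nilpotent.

(ii) {\rm (Kostrikin, \cite{Ko})} If $\mathfrak a\ne 0$ then it has a nonzero abelian ideal.
\end{theorem}

\subsection{The minimal category}\label{minimal}
{\it From here to the end of Section 4 we assume that no $w_c$ vanishes in $\Eng\otimes\kk$.}

Let $\PP_0$ be the free $\kk$-linear symmetric monoidal category on an $n$-Engel operadic Lie algebra $L$. Its objects are $L^{\otimes S}$ for finite sets $S$, and
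$$
\Hom(L^{\otimes S},L^{\otimes b})=\bigoplus_{S=S_1\sqcup\dots\sqcup S_b}\Eng(S_1)\otimes\dots\otimes\Eng(S_b)\otimes\kk,
$$
where all $S_i$ are nonempty. By our assumption $w_c^{\otimes N}\ne 0$ for all $c,N\ge 1$.

A {\it tensor ideal} is a collection of subspaces of the Hom spaces which is closed under composing and tensoring with arbitrary morphisms. By Zorn's lemma there is a tensor ideal maximal among those containing no $w_c^{\otimes N}$. Let $\PP$ be the quotient of $\PP_0$ by this ideal. Then all $w_c^{\otimes N}$ are nonzero in $\PP$, and
\begin{equation}\label{max}
\text{every nonzero tensor ideal of $\PP$ contains some $w_c^{\otimes N}$.}
\end{equation}
Morphisms of $\PP$ with target $L$ will be called {\it operations}.

\subsection{Elements}
Since $\Hom_\PP(\mathbf 1,L)=0$, we have to adjoin elements to $L$. Fix variables $\xi_i$, $i\in\mathbb N$. Let $\PH$ be the category with the same objects as $\PP$, and
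$$
\Hom_{\PH}(U,V)=\prod_{S\subset\mathbb N\text{ finite}}\Hom_\PP(U\otimes L^{\otimes S},V).
$$
We view a morphism as an infinite sum whose $S$-component is multilinear in the $\xi_i$, $i\in S$. Such sums are composed and tensored termwise, discarding the terms in which some $\xi_i$ occurs twice. Then $\PH$ is a symmetric monoidal category containing $\PP$, and
$$
\g:=\Hom_{\PH}(\mathbf 1,L)
$$
is an ordinary $n$-Engel Lie algebra over $\kk$.

A morphism $F:L^{\otimes r}\to V$ of $\PH$ has {\it values} $F(y_1,\dots,y_r)\in\Hom_{\PH}(\mathbf 1,V)$, for $y_i\in\g$. If all its values are zero then $F=0$, since its $S$-component is recovered by substituting distinct $\xi_i$ with $i\notin S$. In particular, $\g$ is not nilpotent. Tensor products of elements of $\g$ are always taken in $\PH$.

Call a morphism $f$ {\it tensor nilpotent} if $f^{\otimes m}=0$ for some $m$. Such morphisms form a tensor ideal of $\PH$. Denote the lower central series by $\gamma_i$. Note that a Lie monomial with $m$ arguments in an ideal $\h$ lies in $\gamma_m(\h)$.

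\begin{lemma}\label{basic}
(i) If $f,f'$ are nonzero morphisms of $\PP$ then $f\otimes f'\ne 0$.

(ii) If a morphism of $\PP$ vanishes on a non-nilpotent subalgebra $\h\subset\g$ then it is zero.

(iii) Let $f$ be a morphism of $\PH$ such that $\omega\circ(f\otimes\Id_{L^{\otimes r}})=0$ for all $r\ge 0$ and all operations $\omega$. Then $f=0$.

(iv) If all values of a morphism $f:L^{\otimes r}\to L$ of $\PH$, $r\ge 0$, lie in a nilpotent ideal of $\g$, then $f$ is tensor nilpotent.
\end{lemma}

\begin{proof}
(i) The morphisms killed by tensoring with a given one form a tensor ideal. So if $f\otimes f'=0$, two applications of \eqref{max} give $w_c^{\otimes N}\otimes w_{c'}^{\otimes N'}=0$. Then $w_{\max(c,c')}^{\otimes(N+N')}=0$, a contradiction.

(ii) The morphisms vanishing on $\h$ form a tensor ideal, since $\h$ is a subalgebra. If this ideal contains $w_c^{\otimes N}$ then it contains $w_N\circ w_c^{\otimes N}$, so $\gamma_N(\gamma_c(\h))=0$. Then $\h$ is solvable, which contradicts Theorem \ref{classical}(i).

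(iii) Passing to components, we may assume that $f$ lies in $\PP$. The morphisms with the stated property form a tensor ideal. If it contains $w_c^{\otimes N}$ then $w_N\circ w_c^{\otimes N}=0$, so $\g$ is solvable, again a contradiction.

(iv) For large $m$ all values of all $\omega\circ(f^{\otimes m}\otimes\Id)$ vanish, so (iii) applies.
\end{proof}

Split $\mathbb N$ into infinite sets $I_1,I_2,\dots$, and put $X_j=\sum_{i\in I_j}\xi_i\in\g$. These elements are generic in the following sense. By a {\it polynomial expression} $F(x_1,\dots,x_r)$ we mean a finite sum of morphisms of $\PH$ with a common target, whose arguments are filled with the letters $x_1,\dots,x_r$, repetitions allowed.

\begin{lemma}\label{generic}
Let $j_1,\dots,j_r$ be distinct, and suppose that $F$ involves no $\xi_i$ with $i\in I_{j_1}\cup\dots\cup I_{j_r}$. The following are equivalent:

(1) $F(X_{j_1},\dots,X_{j_r})=0$;

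(2) the complete linearizations of all multihomogeneous parts of $F$ are zero;

(3) $F(y_1,\dots,y_r)=0$ for all $y_1,\dots,y_r\in\g$.
\end{lemma}

\begin{proof}
Expand each $y_j$ into its components, which are indexed by nonempty sets. A term of $F(y_1,\dots,y_r)$ using the same component twice is zero. Grouping the other terms by the sets of components which they use, we write $F(y_1,\dots,y_r)$ as a sum of values of the complete linearizations. So (2) implies (3). For the elements $X_j$, these groups of terms involve different sets of variables from $I_{j_1}\cup\dots\cup I_{j_r}$, and each group is a complete linearization itself. So (1) implies (2). Clearly (3) implies (1).
\end{proof}

\section{Vanishing of symmetrizers}

\subsection{Auxiliary results on symmetric groups}

\begin{lemma}\label{count}
There are at most $m^e2^{m(e+N)}$ maps $\rho:[1,e]\to[1,N]$ with no strictly decreasing subsequence of length $m$.
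\end{lemma}

\begin{proof}
Color $i\in[1,e]$ by the maximal length of a strictly decreasing subsequence ending at $i$. There are fewer than $m$ colors, and $\rho$ is weakly increasing on each color class. So $\rho$ is determined by the coloring and by the multiset of its values on each class. There are at most $2^{e+N}$ choices for each multiset.
\end{proof}

\begin{lemma}\label{big}
Let $C>0$.

(i) For some $N\ge 1$ there is a nonzero idempotent in $\kk S_N$ which kills all modules of dimension $\le C^N$.

(ii) For some $N\ge 1$ the element $s_N$ kills all $\kk S_N$-modules of dimension $\le C^N$.
\end{lemma}

\begin{proof}
If $\lambda$ runs through partitions of $N\to\infty$ whose hook lengths are $O(\sqrt N)$, then by the hook formula the dimension of the Specht module $S^\lambda$ eventually exceeds $C^N$.

(i) Take $\lambda=(e(p-1),\dots,2(p-1),p-1)$ with $e$ large. Its hook lengths are less than $pe$ and prime to $p$. So $S^\lambda$ is simple and projective, and we may take the idempotent of its block.

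(ii) Let $P\subset\kk S_N$ be a direct summand isomorphic to the projective cover of the trivial module. Its socle is $\kk s_N$. So if $s_Nv\ne 0$ for a vector $v$ in some module, then $a\mapsto av$ embeds $P$ into that module. By Brauer reciprocity, $\dim P\ge\dim S^\lambda$ whenever $S^\lambda$ has a trivial composition factor. By James' theorem (\cite{J}, Theorem 24.4), $S^\lambda$ has a trivial submodule if, for each $i$, the number $\lambda_i+1$ is divisible by the least power of $p$ exceeding $\lambda_{i+1}$. This holds for the square with side $p^e-1$. For large $e$ we get $\dim P>C^N$.
\end{proof}

\subsection{Tensor nilpotent elements}
Let $\n\subset\g$ be the ideal of tensor nilpotent elements.

\begin{proposition}\label{nil}
The Lie algebra $\g/\n$ is nilpotent.
\end{proposition}

\begin{proof}
By Theorem \ref{classical}(ii), the subalgebra generated by all the $X_j$ has an abelian ideal containing some $a=f(X_1,\dots,X_r)\ne 0$, where $f$ is a Lie polynomial. Then $\omega(a,a,X_{r+1},X_{r+2},\dots)=0$ for every operation $\omega$. By Lemma \ref{generic} and Lemma \ref{basic}(iii), $a\otimes a=0$. Applying Lemma \ref{generic} to $f\otimes f$, we see that all values of $f$ lie in $\n$. Thus $f$ is an identity of $\g/\n$. Since $\kk$ is infinite, so are the complete linearizations of its multihomogeneous parts. One of them is nonzero in $\PP$, because $a\ne 0$.

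Hence the tensor ideal of $\PP$ consisting of the morphisms all of whose values are tensor nilpotent is nonzero. By \eqref{max} it contains some $w_c^{\otimes N}$. So all values of $w_c$ lie in $\n$.
\end{proof}

\subsection{Schur finiteness}

\begin{proposition}\label{schur}
For some $N$, a nonzero element of $\kk S_N$ acts by zero on $L^{\otimes N}\in\PP$.
\end{proposition}

\begin{proof}
If $X_1^{\otimes N}=0$ for some $N$, then $s_N$ acts by zero, by Lemma \ref{generic}. Otherwise, by Proposition \ref{nil}, there is a largest $c$ such that $z:=w_c(X_1,\dots,X_c)\notin\n$. Then $[X_{c+1},z]^{\otimes m}=0$ for some $m$. By Lemma \ref{generic},
\begin{equation}\label{rel}
\sum_{\sigma\in S_m}[y_{\sigma(1)},z]\otimes\dots\otimes[y_{\sigma(m)},z]=0\quad\text{for all }y_i\in\g.
\end{equation}
Let $\h\subset\g$ be the ideal generated by $z$. By Lemma \ref{basic}(iv), it is not nilpotent. So by Lemma \ref{basic}(ii), it suffices to find a nonzero element of $\kk S_N$ which kills the span $V$ of the products $v_1\otimes\dots\otimes v_N$, $v_i\in\h$.

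Let $V_e\subset V$ be spanned by the products in which each $v_i$ is obtained from $z$ by applying operators $\ad y$, $y\in\g$, with at most $e$ operators in total. This is an exhaustive filtration by $S_N$-submodules. In $V_e/V_{e-1}$ the order of the operators within each factor is immaterial. So by \eqref{engel} a product is zero there if one of its factors has $n$ or more operators. Hence $V=V_{nN}$.

Fix $e\le nN$ and $y_1,\dots,y_e\in\g$. For $\rho:[1,e]\to[1,N]$, let $v_\rho\in V_e/V_{e-1}$ be the product in which $\ad y_i$ is applied in the factor $\rho(i)$. The $v_\rho$ span a submodule, and $V_e/V_{e-1}$ is the sum of such submodules. Suppose that $i_1<\dots<i_m$ and $\rho(i_1)>\dots>\rho(i_m)$. Moving the operators $\ad y_{i_1},\dots,\ad y_{i_m}$ next to $z$ and using \eqref{rel}, we express $v_\rho$ through elements $v_{\rho'}$ with $\rho'$ lexicographically smaller than $\rho$. So by Lemma \ref{count} our submodule has dimension $\le C^N$, where $C=m^n2^{m(n+1)}$.

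Now choose $N$ and an idempotent as in Lemma \ref{big}(i). This idempotent kills all $V_e/V_{e-1}$, hence it kills $V$.
\end{proof}

\begin{corollary}\label{symm}
For every $r$ and all sufficiently large $N$, the symmetrizer $s_N$ acts by zero on $(L^{\otimes r})^{\otimes N}$.
\end{corollary}

\begin{proof}
Let $0\ne a\in\kk S_m$ kill $L^{\otimes m}$. Multiplying $a$ by a permutation, we may assume that it involves the order reversing permutation. Then a permutation of $L^{\otimes N}$ with a decreasing subsequence of length $m$ is a linear combination of lexicographically smaller ones. By Lemma \ref{count}, the image of $\kk S_N$ in ${\rm End}(L^{\otimes N})$ has dimension $\le C^N$, with $C$ independent of $N$. So its image under the diagonal action on $(L^{\otimes N})^{\otimes r}$ is a $\kk S_N$-module of dimension $\le C^{rN}$. By Lemma \ref{big}(ii), $s_N$ acts by zero for some $N$, and hence for all larger $N$.
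\end{proof}

\section{Traces}

\subsection{The algebra of scalars}
Let $\ell\ge 1$ be the largest integer such that the endomorphism $\delta:=s_\ell$ of $L^{\otimes\ell}$ is nonzero. For a finite set $A$ of variables, let $s(A)$ be the sum of their tensor products in all possible orders. We write $\delta(A)$ for $s(A)$ if $|A|=\ell$.

\begin{lemma}\label{exchange}
If $A,B$ are disjoint, $|A|=\ell$ and $|B|\le\ell$, then
$$
\delta(A)\otimes s(B)=(-1)^{|B|}\sum_{A'\subset A,\ |A'|=|B|}\delta((A\setminus A')\cup B)\otimes s(A').
$$
\end{lemma}

\begin{proof}
For $J\subset B$ put
$$
\Sigma_J=\sum_{K\subset A\cup J,\ |K|=\ell}\delta(K)\otimes s((A\cup B)\setminus K).
$$
This sum is obtained from $s(A\cup J)\otimes s(B\setminus J)$ by shuffling the last $|J|$ tensor factors of $s(A\cup J)$ with those of $s(B\setminus J)$. So $\Sigma_J=0$ for $J\ne\emptyset$. By inclusion and exclusion, $\sum_J(-1)^{|B\setminus J|}\Sigma_J$ is the sum of the terms with $K\supset B$. This gives the formula.
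\end{proof}

In particular, $\delta(A)\otimes\delta(B)=(-1)^\ell\delta(B)\otimes\delta(A)$. So the image of $\delta$ behaves like a line, and its endomorphisms can serve as scalars. Namely, let $T(S)$ be the space of morphisms $t:L^{\otimes S}\otimes L^{\otimes\ell}\to L^{\otimes\ell}$ of $\PP$ which can be written in both of the forms
$$
t=\delta\circ t',\qquad t=t''\circ(\Id\otimes\delta).
$$
We regard the variables in $S$ as parameters and omit them from the notation. For disjoint $S_1,S_2$ define the product $T(S_1)\otimes T(S_2)\to T(S_1\sqcup S_2)$ by
$$
t_1t_2=t_1''\circ(\Id\otimes t_2)=t_1\circ(\Id\otimes t_2').
$$
The equality of these two expressions shows that the product is well defined. It is clearly associative.

\begin{proposition}\label{domain}
We have $t_1t_2=t_2t_1$, and $t_1t_2\ne 0$ if $t_1,t_2\ne 0$.
\end{proposition}

\begin{proof}
For $t\in T(S)$, using first $t'$ and then $t''$, we get
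$$
t(A)\otimes\delta(B)=(-1)^\ell\delta(B)\otimes t(A)=\delta(A)\otimes t(B).
$$
Take $t=t_1$ and apply $t_2''$ to the second factor. This gives $t_1(A)\otimes t_2(B)=\delta(A)\otimes(t_2t_1)(B)$. Now take $t=t_2$ and apply $t_1''$ to the first factor. This gives
$$
t_1(A)\otimes t_2(B)=(t_1t_2)(A)\otimes\delta(B)=\delta(A)\otimes(t_1t_2)(B).
$$
Both statements now follow from Lemma \ref{basic}(i).
\end{proof}

\subsection{Norms}
If a generator $\sigma$ of $\Z/p$ acts on a vector space, put $\Nm=1+\sigma+\dots+\sigma^{p-1}$, and call the vectors in the image of $\Nm$ {\it norms}. For $t\in T(S)$ and a finite set $I$, let $t^I\in T(S\times I)$ be the product of the copies of $t$ in the variables $S\times\{i\}$, $i\in I$. It is invariant under the permutations of $I$.

\begin{proposition}\label{frob}
If $\chi\in T(S)$ and $\chi^{\Z/p}$ is a norm in $T(S\times\Z/p)$, then $\chi=0$.
\end{proposition}

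\begin{proof}
Let $\chi^{\Z/p}=\Nm(\varphi)$. Call an element {\it divisible} if it has the form $\chi_1\chi_2t$, where $\chi_1,\chi_2$ are copies of $\chi$ and $t$ is arbitrary. For such an element,
\begin{equation}\label{div}
(\chi_1\chi_2t)^{\Z/p}=\Nm(\varphi_1\,\chi_2^{\Z/p}\,t^{\Z/p}),
\end{equation}
where $\varphi_1$ is the appropriate copy of $\varphi$. The element under the norm is again divisible, since it contains $p\ge 2$ copies of $\chi$.

Let $b=\chi_1\chi_2$, and let $W_e$ be the $e$-fold wreath power of $\Z/p$, acting on $J_e=(\Z/p)^e$. We claim that $b^{J_e}=\sum_{w\in W_e}w(b_e)$ for some divisible $b_e$. For $e=0$ take $b_0=b$. If the claim holds for $e$, then
$$
b^{J_{e+1}}=\sum_{w\in W_e^p}w(b_e^{\Z/p}),
$$
and by \eqref{div} we have $b_e^{\Z/p}=\Nm(b_{e+1})$ with $b_{e+1}$ divisible. Since $W_{e+1}=W_e^p\rtimes\Z/p$, the claim follows.

For $N=p^e$ we obtain $s_N(b_e)=[S_N:W_e]\,b^{J_e}$. The index is prime to $p$, as $W_e$ is a Sylow subgroup. The left hand side is zero for large $e$, by Corollary \ref{symm}. So $b^{J_e}=0$, and $\chi=0$ by Proposition \ref{domain}.
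\end{proof}

\subsection{Traces of operators of rank one}
Let $E(S)=\Hom_\PP(L^{\otimes S}\otimes L,L)$ be the space of operators on $L$ with parameters $S$. It is spanned by the products of the $\ad x$, $x\in S$, taken in all orders. Operators with disjoint sets of parameters can be composed.

For $a\in E(S)$ let $\partial(a)$ be the sum of the actions of $a$ on the $\ell$ factors of $L^{\otimes\ell}$. It commutes with $\delta$, so we may define
$$
\tr(a):=\delta\circ\partial(a)\in T(S).
$$
Since $\partial([a,b])=[\partial(a),\partial(b)]$, we have $\tr([a,b])=[\tr(a),\tr(b)]$. So by Proposition \ref{domain},
$$
\tr(ab)=\tr(ba).
$$

\begin{theorem}\label{nonnorm}
There exists $r\ge 1$ with the following property. If $\mu_i=\ad x_{i1}\cdots\ad x_{ir}$ for $i\in\Z/p$, then $\tr(\mu_1\cdots\mu_p)$ is not a norm for the action $\sigma(x_{ij})=x_{i+1,j}$.
\end{theorem}

\begin{proof}
Let $v:L^{\otimes Z}\otimes L^{\otimes\ell}\to L$ be an operation with a nonempty set of parameters $Z$, and let $B$ be a set of $\ell-1$ further variables. Define $a_{v,B}\in E(Z\sqcup B)$ and $\chi_{v,B}\in T(Z\sqcup B)$ by
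$$
a_{v,B}(y)=v(\delta(y,B)),\qquad \chi_{v,B}(A)=\delta(v(\delta(A)),B).
$$
By Lemma \ref{exchange},
$$
\delta(A)\otimes s(B)=(-1)^{\ell-1}\sum_{y\in A}\delta(y,B)\otimes s(A\setminus y).
$$
Apply $v$ to the first $\ell$ factors and shuffle the result with the remaining $\ell-1$ factors. This yields
\begin{equation}\label{rankone}
\chi_{v,B}=(-1)^{\ell-1}\tr(a_{v,B}).
\end{equation}

We claim that $\chi_{v,B}\ne 0$ for some $v$. Indeed, the values of all the operations $v\circ(\Id\otimes\delta)$ span an ideal $\h\subset\g$. We have $\Id_L\otimes\delta\ne 0$ by Lemma \ref{basic}(i), so one of these operations is nonzero by Lemma \ref{basic}(iii). By Lemma \ref{basic}(i),(iv), $\h$ is not nilpotent. So $\delta$ does not vanish on $\h$, by Lemma \ref{basic}(ii), which proves the claim.

Fix such a $v$, and put $a=a_{v,B}$. Let $v_i,B_i,a_i$, $i\in\Z/p$, be copies of $v,B,a$ in disjoint variables. Then $a_1\cdots a_p=a_{v',B_p}$, where $v'=a_1\cdots a_{p-1}\circ v_p$. So \eqref{rankone} gives
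$$
(-1)^{\ell-1}\tr(a_1\cdots a_p)=\chi_{v',B_p}=\chi_{v_1,B_p}\,\chi_{v_2,B_1}\cdots\chi_{v_p,B_{p-1}}.
$$
After renaming $B_{i-1}$ as $B_i$, which commutes with $\sigma$, this becomes $\chi_{v,B}^{\Z/p}$. By Proposition \ref{frob} it is not a norm.

Finally, write $a=\sum\lambda_\mu\mu$, where the $\mu$ are monomials of length $r=|Z\sqcup B|\ge 1$, and expand $\tr(a_1\cdots a_p)$. The nonconstant $p$-tuples of monomials form free $\Z/p$-orbits, so by cyclicity of the trace they contribute a norm. The remaining terms are $\lambda_\mu^p\tr(\mu_1\cdots\mu_p)$, so one of them is not a norm.
\end{proof}

\section{Cyclic words in characteristic $p>2n^3$}

\subsection{The statement}
In this section we assume that $p>2n^3$. Let $R$ be a unital associative $\kk$-algebra generated by letters $x_{ij}$, where $i\in\Z/p$ and $1\le j\le r$. Suppose that

(a) $R$ is multigraded by the letters, and all words with a repeated letter are zero;

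(b) the rule $\sigma(x_{ij})=x_{i+1,j}$ defines an automorphism of $R$;

(c) $y^n=0$ for all $y$ in the Lie subalgebra $\mathfrak l\subset R$ generated by the letters.

\begin{theorem}\label{norm}
Let $\mu_i=x_{i1}\cdots x_{ir}$. Then the class of $\mu_1\cdots\mu_p$ in $\overline R:=R/[R,R]$ is a norm.
\end{theorem}

Here $[R,R]$ is the span of the commutators. The proof occupies the rest of this section. Let $\Gamma\subset R^\times$ be the group generated by the elements $1+\lambda x_{ij}$, $\lambda\in\kk$.

\begin{lemma}\label{exp}
Every $a\in\Gamma$ has the form $e^y$ with $y\in\mathfrak l$. In particular, $(a-1)^n=0$.
\end{lemma}

\begin{proof}
Let $y\in\mathfrak l$, let $x$ be a letter, and let $w\in\mathfrak l\cap RxR$. Since $(RxR)^2=0$, the usual formula for the derivative of the exponential gives
$$
e^{y+w}=e^y(1+\psi(\ad y)w),\qquad \psi(t)=\frac{1-e^{-t}}{t}.
$$
It is valid in $R$ because, by (c), it only involves denominators dividing $(2n-1)!$. The operator $\psi(\ad y)$ is unipotent and preserves $\mathfrak l\cap RxR$. Taking $w=\lambda\psi(\ad y)^{-1}x$, we get $e^y(1+\lambda x)=e^{y+w}$. The lemma follows by induction.
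\end{proof}

Define elements of $\Gamma$ by
$$
g_i=(1+x_{i1})\cdots(1+x_{i,r-1}),\qquad g_i'=g_i(1+x_{ir}),
$$
$$
h=g_1\cdots g_p=e^z,\qquad h'=g_1'\cdots g_p'=e^{z'},
$$
where $z,z'\in\mathfrak l$. Since $\sigma(h)=g_1^{-1}hg_1$ and $z=\log h$, and likewise for $h'$, we have
\begin{equation}\label{conj}
\sigma(z)=g_1^{-1}zg_1,\qquad \sigma(z')=(g_1')^{-1}z'g_1'.
\end{equation}
The component of $h'-h$ which involves all the letters is $\mu_1\cdots\mu_p$. So it suffices to prove that for each $1\le j<n$ the $\sigma$-invariant class
$$
f:=z^j-(z')^j\in\overline R
$$
is a norm. We fix such a $j$.

\subsection{Twisted Tate cohomology}
We will need a version of Tate cohomology for an automorphism whose $p$-th power is only homotopic to the identity.

\begin{definition}
A {\it twisted $\Z/p$-module} is a $\kk$-vector space $M$ with commuting operators $u,Q$ such that $u$ is invertible and $Q^2=u^p-1$.
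\end{definition}

Put $\nu=u-1$, so that $Q^2=\nu^p$. Define an operator $D$ on $M\oplus M$ by
$$
D(a,b)=(Qa-\nu^{p-1}b,\ \nu a-Qb).
$$
Then $D^2=0$, and we set $\HH(M)={\rm Ker}D/{\rm Im}D$. A short exact sequence of twisted modules gives an exact triangle of the spaces $\HH$. If $Q=0$ and $ua=a$, and the class of $(a,0)$ vanishes, then $a$ is a norm, since $\nu^{p-1}=\Nm$.

\begin{lemma}\label{induced}
If $M=\bigoplus_{i=0}^{p-1}u^iM'$ for a $Q$-stable subspace $M'$, then $\HH(M)=0$.
\end{lemma}

\begin{proof}
Every $a\in M$ is uniquely written as $\sum_{i=0}^{p-1}\nu^ia_i$ with $a_i\in M'$. Let $D(a,b)=0$. Subtracting a boundary $D(a',0)$, we may assume that $b\in M'$. Then $\nu a=Qb\in M'$. Since $\nu^pa_{p-1}=Q^2a_{p-1}\in M'$, this forces $a=\nu^{p-1}a_{p-1}$. The equation $Qa=\nu^{p-1}b$ now gives $b=Qa_{p-1}$. So $(a,b)=D(0,-a_{p-1})$.
\end{proof}

\subsection{Differential forms}
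Adjoin to $R$ (which is even) a free even variable $g$ and a free odd variable $dg$, and set to zero all words in which some $x_{ij}$ is repeated. Call the resulting superalgebra $\widetilde\Omega$. The {\it length} of a word is the number of occurrences of $g$ and $dg$ in it.

Define odd derivations $d,\iota$ of $\widetilde\Omega$, vanishing on $R$, by
$$
d(g)=dg,\quad d(dg)=0,\qquad \iota(g)=0,\quad \iota(dg)=gz'-zg.
$$
Then $d^2=\iota^2=0$. The derivation $\LL=d\iota+\iota d$ sends $g$ to $gz'-zg$ and $dg$ to $(dg)z'-z\,dg$. Extend $\sigma$ to an automorphism $u$ of $\widetilde\Omega$ by
$$
u(g)=g_1^{-1}gg_1',\qquad u(dg)=g_1^{-1}(dg)g_1'.
$$
It commutes with $d$, and also with $\iota$ by \eqref{conj}. The automorphism $u^p$ fixes $R$ and sends $g$ to $h^{-1}gh'$. All these operators preserve length.

Put $m=n(n-1)$. On words of length $\le m$ the operator $\LL$ is a sum of at most $2m$ commuting operators, each of which inserts $-z$ or $z'$ at a given place and has zero $n$-th power. Any product of more than $2m(n-1)$ of them vanishes. As $2m(n-1)=2n(n-1)^2<p-1$, we conclude that
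\begin{equation}\label{small}
\LL^{p-1}=0\quad\text{and}\quad u^p=e^{\LL}\quad\text{on words of length}\le m.
\end{equation}
This is the step which requires the cubic bound on $p$.

Let $K$ be the span of the elements $(agb-1)^n$, $a,b\in\Gamma$. Let $\Omega$ be the quotient of $\widetilde\Omega$ by the ideal generated by $K$ and $dK$. The space $K$ is stable under rescaling of the letters, so $\Omega$ is multigraded by the letters. It is also stable under $u^{\pm1}$, hence under $\LL=\log(u^p)$, by \eqref{small} and since $n\le m$. As $\iota K=0$ and $\iota dK=\LL K$, the operators $d,\iota,u$ descend to $\Omega$. In $\Omega$ the element $g$ is invertible, with $g^{-1}=\sum_{i<n}(1-g)^i$.

Write $\langle\omega\rangle$ for the class of $\omega\in\Omega$ modulo the span of the supercommutators. Let $M$ be the span of the classes of words of length $\le m$, and define
$$
Q=d+\iota\sum_{i=0}^{p-2}\frac{\LL^i}{(i+1)!}:M\to M.
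$$
By \eqref{small}, $Q^2=e^\LL-1=u^p-1$. So $M$ is a twisted $\Z/p$-module. On $u$-invariant vectors of $M$, or of a quotient of $M$ on which these operators act, we have $\LL=0$ and $Q=d+\iota$. We also regard $\overline R$ as a twisted module, with $u=\sigma$ and $Q=0$. The natural map $\overline R\to M$ commutes with $u$ and $Q$.

For $S\subset\Z/p$ let $M_S\subset M$ be spanned by the words which contain $x_{ir}$ exactly when $i\in S$. Put $F^eM=\bigoplus_{|S|\ge e}M_S$, and define $F^e\overline R$ in the same way. These are filtrations by twisted submodules, and $f\in F^1\overline R$. On the successive quotients, the operators are given by the same formulas with $g_1',z'$ replaced by $g_1,z$.

\begin{proposition}\label{inj}
The map $\HH(F^1\overline R)\to\HH(F^1M)$ is injective.
\end{proposition}

\begin{proof}
On $F^eM/F^{e+1}M=\bigoplus_{|S|=e}M_S$ the operator $Q$ preserves each summand, while $u$ maps $M_S$ onto $M_{S+1}$. For $0<e<p$ the group $\Z/p$ acts freely on the subsets of size $e$, so Lemma \ref{induced} applies to this quotient. Hence $\HH(F^pM)\to\HH(F^1M)$ is an isomorphism. The same holds for $\overline R$. So it suffices to show that $F^p\overline R\to F^pM$ is a split injection of twisted modules.

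By Lemma \ref{exp}, the substitution $g\mapsto 1$, $dg\mapsto 0$ kills $K$ and $dK$. So it defines a homomorphism $\Omega\to R$, and a retraction $F^pM\to F^p\overline R$. Since $F^{p+1}M=0$, on $F^pM$ the operator $u$ conjugates $g$ and $dg$ by $g_1$, while $\iota$ replaces $dg$ by $gz-zg$. Therefore the retraction commutes with $u$ and kills the images of $d$ and $\iota$, as required.
\end{proof}

\subsection{The Chern--Simons form}
Put $d'=d+\iota$ and $\theta=g^{-1}dg\in\Omega$. Then
$$
d'\theta=-\theta^2+z'-g^{-1}zg,\qquad (d')^2\theta=\LL\theta=[\theta,z'].
$$
For a central variable $t$ define
$$
\Phi_t=-z'+t\,d'\theta+t^2\theta^2=-(1-t)z'-t\,g^{-1}zg+(t^2-t)\theta^2.
$$
We have $d'\Phi_t=t[\theta,z']-t^2[\theta,d'\theta]=-t[\theta,\Phi_t]$. It follows that
$$
j\,d'\langle\theta\Phi_t^{j-1}\rangle=j\langle(d'\theta+2t\theta^2)\Phi_t^{j-1}\rangle=\frac{\partial}{\partial t}\langle\Phi_t^j\rangle.
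$$
All these polynomials in $t$ have degree at most $2j<p-1$, so they can be integrated. Thus the form
$$
\alpha=j\int_0^1\langle\theta\Phi_t^{j-1}\rangle\,dt
$$
satisfies
\begin{equation}\label{cs}
d'\alpha=\langle\Phi_1^j\rangle-\langle\Phi_0^j\rangle=(-1)^j\langle z^j-(z')^j\rangle.
\end{equation}

The elements $\theta$, $\theta^2=-d\theta$ and $g^{-1}zg$ are combinations of words of length $\le n$. So $\alpha$ is a combination of words of length $\le jn\le m$, that is, $\alpha\in M$. By \eqref{conj}, $u$ conjugates each of $\theta$, $z'$, $g^{-1}zg$ by $g_1'$. Hence $u\alpha=\alpha$, and \eqref{cs} says that
\begin{equation}\label{bound}
D(\alpha,0)=((-1)^jf,0)\quad\text{in }M\oplus M.
\end{equation}

\begin{lemma}\label{poincare}
There exists $\beta\in M$ such that $u\beta\equiv\beta$ and $Q\beta\equiv\alpha$ modulo $F^1M$.
\end{lemma}

\begin{proof}
Modulo $F^1$ we have $z'=z$. Consider the superalgebra
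$$
\Omega_0=\kk\langle z,y,dy\rangle/(y^n,\,d(y^n)),
$$
in which $z$ is now a free even variable. Give it the odd derivation $d'$ with $d'z=0$, $d'y=dy$, $d'(dy)=yz-zy$. The above formulas with $g=1+y$ and $z'=z$ define a class $\alpha_0$ in $\Omega_0$ modulo supercommutators, and the computation of \eqref{cs} gives $d'\alpha_0=0$.

The algebra $\Omega_0$ is graded by the number of occurrences of $y$ and $dy$, and $d'$ preserves this grading. The homogeneous components $\alpha_{0,e}$ of $\alpha_0$ have degrees $1\le e\le m<p$. Here the lower bound holds because of the factor $\theta$, and the upper bound follows as for $\alpha$. Let $\varepsilon$ be the odd derivation with $\varepsilon(dy)=y$ and $\varepsilon(y)=\varepsilon(z)=0$. It preserves the relations, and $d'\varepsilon+\varepsilon d'$ acts in degree $e$ by multiplication by $e$, as one checks on the generators. So $\beta_0=\sum_ee^{-1}\varepsilon(\alpha_{0,e})$ satisfies $d'\beta_0=\alpha_0$.

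Let $\beta\in M$ be obtained from $\beta_0$ by substituting $y=g-1$ and $z=\log h$. Then $d'\beta\equiv\alpha$ modulo $F^1M$. Modulo $F^1$ the automorphism $u$ conjugates each of $z$, $g$, $dg$ by $g_1$. So $u\beta\equiv\beta$, and hence $Q\beta\equiv d'\beta\equiv\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{norm}]
By Lemma \ref{poincare}, the vector $(\alpha,0)-D(\beta,0)$ lies in $F^1M\oplus F^1M$. By \eqref{bound}, its image under $D$ is $((-1)^jf,0)$. So the class of $(f,0)$ vanishes in $\HH(F^1M)$. By Proposition \ref{inj} it vanishes in $\HH(F^1\overline R)$. Hence $f$ is a norm.
\end{proof}

\section{The nilpotency theorem}

\subsection{Engel Lie algebras}

\begin{theorem}\label{main}
For every $n\ge 2$ there exists $c=c(n)$ with the following properties.

(i) The degree $c$ component $\Eng(c)$ of the $n$-Engel operad is a finite abelian group whose order has no prime divisors greater than $2n^3$.

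(ii) For every prime $p>2n^3$, every $n$-Engel operadic Lie algebra in an $\mathbb F_p$-linear symmetric monoidal category satisfies $w_c=0$. In particular, every $n$-Engel Lie algebra over a field of characteristic $p>2n^3$ is nilpotent of class less than $c$.
\end{theorem}

\begin{proof}
Fix $p>2n^3$, and suppose that no $w_c$ vanishes in $\Eng\otimes\kk$. Then Sections 2--4 apply. Take $r$ as in Theorem \ref{nonnorm}. Let $R=\bigoplus_SE(S)$, where $S$ runs over the subsets of $\{x_{ij}\}$, and operators with a common parameter have zero product. This algebra satisfies (a) and (b) of Section 5, and it satisfies (c) by \eqref{engel}. The map $\tr:R\to\bigoplus_ST(S)$ is multigraded, commutes with $\sigma$, and kills $[R,R]$. So $\tr(\mu_1\cdots\mu_p)$ is a norm by Theorem \ref{norm}. This contradicts Theorem \ref{nonnorm}.

The group $\Eng(c)$ is generated by the permutations of $w_c$. So for each $p>2n^3$ we have $\Eng(c)\otimes\mathbb F_p=0$ for some $c$, and this equality for one $c$ implies it for all larger $c$. Using one such prime, we find $c_0$ for which $\Eng(c_0)$ is finite. This $c_0$ serves all primes except the finitely many divisors of $|\Eng(c_0)|$. Increasing it to serve those divisors which exceed $2n^3$, we obtain (i). Clearly (i) implies (ii).
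\end{proof}

Note that (i) contains Zelmanov's theorem in characteristic zero, which was not used in the proof.

\subsection{Applications to groups}
A group is called $n$-Engel if it satisfies the law $[\dots[[x,y],y],\dots,y]=1$ with $n$ occurrences of $y$.

\begin{corollary}
A locally nilpotent $n$-Engel group $G$ with no elements of prime order $\le 2n^3$ is nilpotent of class less than $c(n)$. In particular, this holds for all finite $n$-Engel $p$-groups with $p>2n^3$.
\end{corollary}

\begin{proof}
We may assume that $G$ is finitely generated, hence nilpotent. It is standard that the Lie ring $\bigoplus_i\gamma_i(G)/\gamma_{i+1}(G)$ satisfies \eqref{engel} (see \cite{T}). So its components of degree $\ge c$ are killed by $|\Eng(c)|$. By Theorem \ref{main}(i), $\gamma_c(G)$ is a finite group whose order has only prime divisors $\le 2n^3$. Hence it is trivial.
\end{proof}

\begin{corollary}
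Let $A$ be an associative unital $\mathbb F_p$-algebra of any dimension, and let $G\subset A^\times$ be a subgroup with $(g-1)^n=0$ for all $g\in G$. If $p>16n^3$, then
$$
(g_1-1)\cdots(g_c-1)=0
$$
for all $g_1,\dots,g_c\in G$, where $c=c(2n)$.
\end{corollary}

\begin{proof}
Let $\mathfrak l\subset A$ be the Lie algebra generated by the elements $\log g$, $g\in G$. For any such elements $x_1,\dots,x_r$, the polynomial $(e^{t_1x_1}\cdots e^{t_rx_r}-1)^n$ has degree less than $p$ in each $t_i$ and vanishes on $\mathbb F_p^r$. So it is zero. Hence the identity $(g-1)^n=0$ holds in the group generated by the elements $1+\epsilon_i\log g$, where the $\epsilon_i$ are central variables with $\epsilon_i^2=0$.

Let $y_1,\dots,y_n$ be Lie monomials in the generators of $\mathfrak l$. Taking group commutators, we find in this group elements $1+\eta_iy_i$, where the $\eta_i$ are products of disjoint sets of the variables $\epsilon$. The identity for their product gives $\sum_\sigma y_{\sigma(1)}\cdots y_{\sigma(n)}=0$. Thus $y^n=0$ for all $y\in\mathfrak l$.

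Consider the Lie algebra of matrices $Y=\left(\begin{smallmatrix}y&a\\0&0\end{smallmatrix}\right)$ with $y\in\mathfrak l$, $a\in A$. For any two such matrices we have $Y^nY'=0$. So this Lie algebra is $2n$-Engel, and Theorem \ref{main} applies to it. It follows that any product of $c$ elements of $\mathfrak l$ is zero. It remains to note that $g-1$ is a polynomial in $\log g$ without constant term.
\end{proof}

By Example \ref{ver}, the hypothesis of Theorem \ref{main}(ii) cannot be weakened to $p\ge n+2$.

\begin{question}\label{ques}
Is every $n$-Engel Lie algebra of characteristic $p>n+2$ nilpotent?
\end{question}

Since Sections 2--4 only use that $p>n$, nilpotency holds for every pair $p>n$ for which the conclusion of Theorem \ref{norm} is valid.

\begin{thebibliography}{99999}

\bibitem[AR]{AR} S. I. Adian, N. N. Repin, An exponential lower bound for the nilpotency class of Engel Lie algebras, Mat. Zametki 39 (1986), 444--452.

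\bibitem[AMM]{AMM} A. Alekseev, A. Malkin, E. Meinrenken, Lie group valued moment maps, J. Differential Geom. 48 (1998), 445--495.

\bibitem[ACE]{ACE} I. Angiono, A. Czenky, P. Etingof, V. Ostrik, J. Plavnik, G. Sanmarco, Lie algebras in symmetric tensor categories, arXiv:2610.27492.

\bibitem[CS]{CS} S.-S. Chern, J. Simons, Characteristic forms and geometric invariants, Ann. of Math. 99 (1974), 48--69.

\bibitem[CEO]{CEO} K. Coulembier, P. Etingof, V. Ostrik, On Frobenius exact symmetric tensor categories, with an appendix by A. Kleshchev, Ann. of Math. 197 (2023), 1235--1279.

\bibitem[DT]{DT} C. d'Elb\'ee, G. Traustason, Wilson conjecture for omega-categorical Lie algebras, the Kostrikin case, arXiv:2612.00351.

\bibitem[E]{E} P. Etingof, Koszul duality and the PBW theorem in symmetric tensor categories in positive characteristic, arXiv:1603.08133.

\bibitem[H]{H} P. J. Higgins, Lie rings satisfying the Engel condition, Proc. Cambridge Philos. Soc. 50 (1954), 8--15.

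\bibitem[J]{J} G. D. James, The representation theory of the symmetric groups, Lecture Notes in Math. 682, Springer, 1978.

\bibitem[Ke]{Ke} A. R. Kemer, The standard identity in characteristic $p$: a conjecture of I. B. Volichenko, Israel J. Math. 81 (1993), 343--355.

\bibitem[Ko]{Ko} A. I. Kostrikin, Around Burnside, Springer, 1990.

\bibitem[La]{La} V. N. Latyshev, On Regev's theorem on identities in a tensor product of PI-algebras, Uspekhi Mat. Nauk 27 (1972), no. 4, 213--214.

\bibitem[O]{O} V. Ostrik, On symmetric fusion categories in positive characteristic, arXiv:1503.01492.

\bibitem[R1]{R1} Yu. P. Razmyslov, On Lie algebras satisfying the Engel condition, Algebra and Logic 10 (1971), 21--29.

\bibitem[R2]{R2} Yu. P. Razmyslov, Identities of algebras and their representations, AMS, Providence, 1994.

\bibitem[T]{T} G. Traustason, Engel groups, in: Groups St Andrews 2009 in Bath, Vol. 2, Cambridge University Press, 2011.

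\bibitem[V1]{V1} M. Vaughan-Lee, 5-Engel Lie algebras, preprint, 2024; 5-Engel Lie algebras II, arXiv:2410.11524.

\bibitem[V2]{V2} M. Vaughan-Lee, On Zel'manov's global nilpotence theorem for Engel Lie algebras, arXiv:2507.21677.

\bibitem[Z1]{Z1} E. I. Zelmanov, Engel Lie algebras, Siberian Math. J. 29 (1988), 777--781.

\bibitem[Z2]{Z2} E. Zelmanov, Lie algebras and torsion groups with identity, J. Comb. Algebra 1 (2017), 289--340.

\bibitem[Zu]{Zu} K. A. Zubrilin, Algebras satisfying Capelli identities, Sb. Math. 186 (1995), 359--370.

\end{thebibliography}
\end{document}
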